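\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title{Smooth Fano varieties with one-cycles of unbounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{introprop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{deflemma}[equation]{Definition/Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
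\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}

\begin{document}

\begin{abstract}
In every characteristic $p>0$, we construct smooth Fano varieties whose
Chow group of one-cycles is generated neither by rational curves nor by
the curves of any bounded genus. We also show that the Griffiths group
of one-cycles on these varieties has infinite $p$-torsion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{One-cycles on Fano varieties}
A smooth projective variety $X$ over an algebraically closed field is
\emph{Fano} if $-K_X$ is ample. In any characteristic, two points of such
a variety can be joined by a chain of rational curves
\cite[Thm.~V.2.13]{Kol}. It follows that some fixed positive multiple of
every one-cycle on $X$ is rationally equivalent to an integral
combination of rational curves \cite[Prop.~3.1]{TZ}. With rational
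coefficients, then, the rational curves account for the whole Chow group
$\CH_1(X)$. The integral structure is harder to understand, and we
measure it with the following groups.

\begin{definition}
Let $A_1(X)$ be the group of one-cycles on $X$ modulo algebraic
equivalence. For $g\geq 0$, let $A_1(X)_{\leq g}$ be the subgroup
generated by the integral curves of geometric genus at most $g$. The
\emph{Griffiths group} $\Griff_1(X)\subseteq A_1(X)$ consists of the
classes that vanish in \'etale cohomology with $\Z_\ell$-coefficients for
every prime $\ell$ different from the characteristic.
\end{definition}

The expected picture for a Fano variety is that
$A_1(X)_{\leq 0}=A_1(X)$ and $\Griff_1(X)=0$.

\subsection{New results}
We show that both expectations fail in every positive characteristic,
and that each fails by an infinite amount.

\begin{maintheorem}
Let $k$ be an algebraically closed field of characteristic $p>0$. In
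every sufficiently large dimension there is a smooth Fano variety $X$
over $k$ with the following properties.
\begin{enumerate}
\item For every $g\geq 0$, the subgroup $A_1(X)_{\leq g}$ has infinite
index in $A_1(X)$. In particular, $\CH_1(X)$ is generated neither by
rational curves nor by curves of bounded genus.
\item The groups $\Griff_1(X)[p]$ and $\Griff_1(X)/p$ are infinite. In
particular, $A_1(X)$ is not finitely generated.
\end{enumerate}
\end{maintheorem}

Both parts are detected by one homomorphism $\tau\colon A_1(X)\to k$,
which is defined by a residue formula from three locally exact one-forms
on $X$. Its image is infinite, but it takes only finitely many values on
curves of bounded genus. The variety $X$ is a product of three Fano
varieties, each carrying one of the forms. These factors come from an
extension result, whose full statement is
Proposition~\ref{prop-extension}.

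\begin{introprop}
Let $\alpha$ be a nonzero, locally exact one-form on a smooth projective
curve $D$, and suppose that $\alpha$ has a zero of order at least $p$.
Then there are a smooth Fano variety $W$, a locally exact one-form $\eta$
on $W$, and a morphism $i\colon D\to W$ with $i^*\eta=\alpha$.
\end{introprop}

\subsection{Motivation from rationally connected varieties}
Koll\'ar and Voisin, and Totaro in dimension three, asked whether the
integral Hodge classes of one-cycles on a complex rationally connected
variety are generated by rational curves (cf.\ \cite[Question~1.1]{TZ}).
In response, Tian and Zong \cite[Thm.~1.3]{TZ} proved that rational curves
generate $\CH_1(X)$ for every smooth, proper, \emph{separably} rationally
connected variety $X$ over an algebraically closed field.

Voisin also asked whether $\Griff_1(X)$ vanishes for every complex Fano
variety (cf.\ \cite[Question~1.1]{Pan}). Cases of large index were treated
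in \cite{TZ,MP}. Tian and Xu \cite[Thm.~1.7]{TX} have recently proved that
the $\ell$-primary Griffiths group of one-cycles vanishes on all smooth
projective separably rationally connected varieties.

In characteristic zero these theorems cover all Fano varieties. In
characteristic $p$ they leave both questions open for Fano varieties that
are not separably rationally connected. The Main Theorem answers both in
the negative. It also shows that allowing curves of a fixed higher genus,
even one depending on $X$, does not restore the conclusion of Tian and
Zong.

\subsection{Prior examples}
Waldron and Witaszek \cite{WW} recently constructed a smooth Fano fourfold
in characteristic $2$ that has $H^1(\OO)\neq0$ and is not separably
uniruled. It is the quotient of a complete intersection by the derivation
$\sum x_i^2\,\partial/\partial x_i$. This derivation, together with the
device of taking the quotient of a subvariety that avoids its zeros,
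appears in Maddock's construction of irregular del Pezzo surfaces over
imperfect fields \cite{Mad}. The general theory of such quotients is due
to Ekedahl \cite{Eke}.

We use the same derivation, in arbitrary characteristic. As in \cite{WW},
the quotient carries a nonzero map from an ample line bundle to its
cotangent bundle, and an invariant linear form produces a global one-form.
The new point in our construction is that the quotient receives a
prescribed curve with a prescribed form. The hypothesis on that form is
the one used by Tango \cite{Tan} to produce cohomology classes killed by
Frobenius.

Our cycles come from the cube of a supersingular elliptic curve $E$.
Gordon and Joshi \cite{GJ} proved that $\Griff_1(E^3)$ is a $p$-primary
torsion group over $\overline{\F}_p$. We prove along the way that this
group is infinite. This contradicts the vanishing asserted in \cite{Gre};
see Remark~\ref{rem-conflict}.

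\subsection{A brief outline}
In \S\ref{sec-triple} we define $\tau$ and show that it respects algebraic
equivalence. In \S\ref{sec-hermitian} we evaluate it on Hermitian curves
in $E^3$. The facts we need about quotients by derivations are collected
in \S\ref{sec-quotients} and are applied in \S\ref{sec-construction} to
prove the extension result. In \S\ref{sec-main} we transfer the cycles
from $E^3$ to a Fano variety and prove the Main Theorem.

\bigskip
\begin{center}{\sc Notation}\end{center}
\begin{itemize}
\renewcommand{\labelitemi}{$\cdot$}
\item $k$ is an algebraically closed field of characteristic $p>0$.
\item Varieties and curves over $k$ are integral, and points are closed
unless they are called generic.
\item A \emph{primitive} of a one-form $\omega$ is a function $f$ with
$df=\omega$. On a smooth variety, two regular (resp.\ rational) primitives
differ by the $p$th power of a regular (resp.\ rational) function.
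\item A one-form on a smooth variety is \emph{locally exact} if it has a
regular primitive in a Zariski neighborhood of every point.
\item $\equiv$ denotes numerical equivalence of divisors.
\end{itemize}

\section{A triple product of locally exact one-forms}\label{sec-triple}

In this section we attach an invariant of one-cycles to any three locally
exact one-forms. It is a kind of iterated integral, and plays the role
that Harris's harmonic volume \cite{Har} plays over the complex numbers.
With the bracket of Definition/Lemma~\ref{def-bracket} below, the result
is as follows.

\begin{proposition}\label{prop-tau}
Let $\boldsymbol\omega=(\omega_1,\omega_2,\omega_3)$ be a triple of
locally exact one-forms on a smooth projective variety $V$. There is a
homomorphism $\tau_{\boldsymbol\omega}\colon A_1(V)\to k$ with the
following properties.
\begin{enumerate}
\item For every morphism $\nu\colon C\to V$ from a smooth projective curve,
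\[
\tau_{\boldsymbol\omega}(\nu_*[C])
=\langle\nu^*\omega_1,\nu^*\omega_2,\nu^*\omega_3\rangle .
\]
\item For every morphism $\varphi\colon V'\to V$ of smooth projective
varieties,
$\tau_{\boldsymbol\omega}\circ\varphi_*=\tau_{\varphi^*\boldsymbol\omega}$.
\end{enumerate}
\end{proposition}

\subsection{The triple product on a curve}
If $\omega=df$ and $g$ is a rational function, then
$g^p\omega=d(g^pf)$ has no residues. We use this repeatedly.

\begin{deflemma}\label{def-bracket}
Let $\omega_1,\omega_2,\omega_3$ be locally exact one-forms on a smooth
projective curve $C$. Choose a rational primitive $f_1$ of $\omega_1$ and,
for each point $Q\in C$, a primitive $y_{2,Q}\in\OO_{C,Q}$ of $\omega_2$.
Then
\[
\langle\omega_1,\omega_2,\omega_3\rangle
:=\sum_{Q\in C}\Res_Q\bigl(f_1\,y_{2,Q}\,\omega_3\bigr)\in k
\]
is independent of these choices and is $k$-linear in each argument.
Pulling the three forms back along a finite morphism of smooth projective
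curves multiplies the bracket by the degree of the morphism.
\end{deflemma}

\begin{proof}
Only the poles of $f_1$ contribute, so the sum is finite.

Suppose that $y_{2,Q}$ is changed by $g^p$, with $g\in\OO_{C,Q}$. Write
$f_1=y_{1,Q}+h^p$, where $y_{1,Q}$ is a primitive of $\omega_1$ regular at
$Q$. The term at $Q$ changes by the residue of
$y_{1,Q}\,g^p\omega_3+(gh)^p\omega_3$. The first summand is regular at $Q$
and the second is exact, so this residue is zero.

Suppose next that $f_1$ is changed by $g^p$, with $g\in k(C)$. Fix a
rational primitive $f_2$ of $\omega_2$. Each $f_2-y_{2,Q}$ is a $p$th
power, so the sum changes by
\[
\sum_Q\Res_Q(g^py_{2,Q}\,\omega_3)=\sum_Q\Res_Q(g^pf_2\,\omega_3),
\]
which vanishes by the residue theorem.

Linearity is now clear. If $\varphi\colon C'\to C$ is finite, we may
compute on $C'$ with the pulled-back primitives. The last assertion then
follows from the formula
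$\Res_{Q'}(\varphi^*\gamma)=e_{Q'}\Res_{\varphi(Q')}(\gamma)$, where
$e_{Q'}$ is the ramification index.
\end{proof}

\subsection{Invariance under algebraic equivalence}
We recall the residues of a rational two-form $\Theta$ on a smooth
projective surface $S$. Let $Q$ be a point of a curve $\Gamma\subset S$,
and let $\widetilde\Gamma$ be the normalization of $\Gamma$. Each point of
$\widetilde\Gamma$ over $Q$ determines a two-dimensional local field
$k(\!(u)\!)(\!(t)\!)$ containing $k(S)$, in which $t$ is a uniformizer along
$\Gamma$. One defines $\Res_{Q,\Gamma}(\Theta)$ as the sum, over these
points, of the coefficient of $u^{-1}t^{-1}du\wedge dt$ in $\Theta$.

It is immediate from the expansion that $\Res_{Q,\Gamma}$ kills exact
forms, and forms that are regular at the generic point of $\Gamma$.
Likewise, if a rational one-form $\gamma$ is regular at the generic point
of $\Gamma$ and $h\in k(S)^\times$, then
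\begin{equation}\label{eq-log-residue}
\Res_{Q,\Gamma}\Bigl(\gamma\wedge\frac{dh}{h}\Bigr)
=\ord_\Gamma(h)\sum_{\widetilde Q\mapsto Q}
\Res_{\widetilde Q}\bigl(\gamma|_{\widetilde\Gamma}\bigr).
\end{equation}

\begin{theorem}[Parshin]\label{thm-parshin}
The residues $\Res_{Q,\Gamma}(\Theta)$ are independent of the local
parameters, and all but finitely many of them vanish. They satisfy
\[
\sum_{Q\in\Gamma}\Res_{Q,\Gamma}(\Theta)=0\ \text{ for each }\Gamma,
\qquad
\sum_{\Gamma\ni Q}\Res_{Q,\Gamma}(\Theta)=0\ \text{ for each }Q.
\]
\end{theorem}

\begin{proof}
See \cite{Par}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tau}]
For a curve $\Gamma\subseteq V$, let $\tau_{\boldsymbol\omega}(\Gamma)$ be
the bracket of the three forms pulled back to $\widetilde\Gamma$, and
extend additively to one-cycles. Properties (1) and (2) hold at the level
of cycles by Definition/Lemma~\ref{def-bracket}; note that one-forms pull
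back to zero along a constant map.

We show that $\tau_{\boldsymbol\omega}$ respects rational equivalence. By
(2) and resolution of singularities for surfaces, it suffices to prove
that $\tau_{\boldsymbol\omega}(\divi h)=0$ when $V=S$ is a smooth
projective surface and $h\in k(S)^\times$.

Choose a finite open cover $\{U_a\}$ of $S$ and primitives
$y_{1,a},y_{2,a}\in\OO(U_a)$ of $\omega_1,\omega_2$. For each point $Q$,
choose an index $a(Q)$ with $Q\in U_{a(Q)}$. For each curve $\Gamma$,
choose an index $a(\Gamma)$ such that $U_{a(\Gamma)}$ meets $\Gamma$. Fix
rational primitives $f_2,f_3$ of $\omega_2,\omega_3$, and put
\[
\Theta:=f_2\,\omega_3\wedge\frac{dh}{h},\qquad
r(Q,\Gamma):=\Res_{Q,\Gamma}\bigl((y_{1,a(\Gamma)}-y_{1,a(Q)})\,\Theta\bigr).
\]
Only the finitely many two-forms $y_{1,a}\Theta$ occur here, so the sums
below have finitely many nonzero terms. Theorem~\ref{thm-parshin} gives
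\begin{equation}\label{eq-total}
\sum_{Q,\Gamma}r(Q,\Gamma)
=\sum_\Gamma\sum_{Q\in\Gamma}\Res_{Q,\Gamma}(y_{1,a(\Gamma)}\Theta)
-\sum_Q\sum_{\Gamma\ni Q}\Res_{Q,\Gamma}(y_{1,a(Q)}\Theta)=0 .
\end{equation}

We now compute $r(Q,\Gamma)$ in a second way. Both factors of
\[
(y_{1,a(\Gamma)}-y_{1,a(Q)})\,(f_2-y_{2,a(Q)})
\]
are $p$th powers, so the product equals $g^p$ for some $g\in k(S)$. The
form $g^p\omega_3\wedge dh/h=d(g^pf_3\,dh/h)$ is exact. Hence
\[
r(Q,\Gamma)=\Res_{Q,\Gamma}\Bigl((y_{1,a(\Gamma)}-y_{1,a(Q)})\,
y_{2,a(Q)}\,\omega_3\wedge\frac{dh}{h}\Bigr).
\]
The one-form in front of $dh/h$ is regular at the generic point of
$\Gamma$, and its part $y_{1,a(Q)}\,y_{2,a(Q)}\,\omega_3$ is regular at
$Q$. By \eqref{eq-log-residue},
\[
r(Q,\Gamma)=\ord_\Gamma(h)\sum_{\widetilde Q\mapsto Q}
\Res_{\widetilde Q}\bigl((y_{1,a(\Gamma)}\,y_{2,a(Q)}\,\omega_3)
|_{\widetilde\Gamma}\bigr).
\]
On $\widetilde\Gamma$, the function $y_{1,a(\Gamma)}$ is a rational
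primitive of $\omega_1$, and $y_{2,a(Q)}$ is a primitive of $\omega_2$
regular at $\widetilde Q$. Summing over $Q\in\Gamma$ therefore gives
$\ord_\Gamma(h)\,\tau_{\boldsymbol\omega}(\Gamma)$, and \eqref{eq-total}
says that $\tau_{\boldsymbol\omega}(\divi h)=0$.

Finally, the algebraically trivial classes form a divisible subgroup of
$\CH_1(V)$, because that subgroup is generated by homomorphic images of
the groups of $k$-points of Jacobians. Since $k$ is killed by $p$, the map
$\tau_{\boldsymbol\omega}$ vanishes on them.
\end{proof}

\section{Hermitian curves in the cube of a supersingular elliptic curve}
\label{sec-hermitian}

Our next task is to find one variety on which $\tau$ takes infinitely many
values. Throughout this section $k=\overline{\F}_p$. Let $E$ be a
supersingular elliptic curve defined over $\F_p$, and let $\omega$ be a
nonzero invariant one-form on $E$. The Cartier operator kills $\omega$, so
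$\omega$ is locally exact. Write $\tau_E\colon A_1(E^3)\to k$ for the
homomorphism attached to the pull-backs of $\omega$ along the three
projections.

\begin{proposition}\label{prop-infinite}
The group $\tau_E(\Griff_1(E^3))$ is infinite.
\end{proposition}

\subsection{A residue computation}
Let $q$ be a power of $p$. The Hermitian curve $C$ is the smooth plane
curve with affine equation
\[
v^q+v=u^{q+1}.
\]
Its regular one-forms are the forms $F(u,v)\,du$ with $\deg F\leq q-2$.
It has the automorphisms
\begin{align*}
\mu_\lambda(u,v)&=(\lambda u,\lambda^{q+1}v),
&&\lambda\in\F_{q^2}^\times,\\
\sigma_{a,b}(u,v)&=(u+a,\ v+a^qu+b),
&&a\in\F_{q^2},\quad b^q+b=a^{q+1},\\
\iota(u,v)&=(u/v,\ 1/v).
\end{align*}
The $\sigma_{a,b}$ form a group $U$ of order $q^3$. Since $dv=u^q\,du$,
\begin{equation}\label{eq-iota}
\iota^*du=d(u/v)=\frac{v-u^{q+1}}{v^2}\,du=-v^{q-2}\,du .
\end{equation}
The form $du$ is regular and is killed by the Cartier operator, so it is
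locally exact. So are its images under automorphisms. Fix $b$ with
$b^q+b=1$ and put
\[
\omega':=(v+u+b)^{q-2}\,du=-\sigma_{1,b}^*\,\iota^*du .
\]

\begin{lemma}\label{lem-residue}
We have $\langle\,\iota^*du,\ du,\ \omega'\,\rangle=1$.
\end{lemma}

\begin{proof}
Let $O$ be the origin and $\infty$ the point at infinity. The function $u$
is a uniformizer at $O$ and has a pole of order $q$ at $\infty$, while
$\divi(v)=(q+1)(O-\infty)$. So $O$ is the only pole of the primitive $u/v$
of $\iota^*du$. At $O$ we use the primitive $u$ of $du$. The equation of
$C$ gives $u/v=u^{-q}(1+v^{q-1})$, so the bracket equals
\[
\Res_O\bigl(u^{1-q}\,(1+v^{q-1})\,(v+u+b)^{q-2}\,du\bigr).
\]
The terms divisible by $v$ are regular at $O$, because $v$ vanishes there
to order $q+1$. What remains is the coefficient of $u^{q-2}$ in
$(u+b)^{q-2}$, which is $1$.
\end{proof}

\subsection{Maps to the elliptic curve}
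Let
\[
\Lambda:=\{\varphi^*\omega : \varphi\colon C\to E\text{ a morphism}\}
\subseteq H^0(C,\Omega_C).
\]
This is an additive subgroup because $\omega$ is invariant, and it is
stable under the automorphisms of $C$.

\begin{lemma}\label{lem-lattice}
There is a constant $c\in k^\times$ with $c\,du\in\Lambda$.
\end{lemma}

\begin{proof}
The Hermitian curve is supersingular \cite[Prop.~2.3]{Pri}, so its
Jacobian is isogenous to a power of $E$. Hence there is a nonconstant
morphism $\varphi\colon C\to E$, and we choose one of least degree. If
$\varphi$ were inseparable, it would factor through the Frobenius
endomorphism of $E$, contradicting minimality. Thus
$\varphi^*\omega\neq0$.

The $U$-orbit of $\varphi^*\omega$ spans a nonzero finite $\F_p$-subspace
of $\Lambda$. As $U$ is a $p$-group, it fixes a nonzero element
$F(u,v)\,du$ of this subspace. Since $\deg F\leq q-2$ is less than the
degree of $C$, the polynomial $F$ is itself invariant. It is invariant
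under the $q$ translations of $v$ by the roots of $T^q+T$, so it does not
involve $v$. It is then invariant under $q^2$ translations of $u$, so it
is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-infinite}]
Let $\lambda\in\F_{q^2}^\times$. Applying automorphisms of $C$ to the form
in Lemma~\ref{lem-lattice}, we see that
\[
\lambda c\,\iota^*du,\qquad c\,du,\qquad c\,\omega'
\]
all lie in $\Lambda$. Morphisms $C\to E$ that realize these forms are the
components of a morphism $\Phi_\lambda\colon C\to E^3$. By
Lemma~\ref{lem-residue},
\[
\tau_E(\Phi_{\lambda*}[C])=\lambda c^3 .
\]
So $\tau_E$ takes at least $q^2-1$ values. As $q$ was arbitrary, its image
is infinite.

Let $N\subseteq A_1(E^3)$ be the subgroup of numerically trivial classes.
The group $A_1(E^3)/N$ is finitely generated. Hence
$\tau_E(A_1(E^3))/\tau_E(N)$ is finitely generated and killed by $p$, so
it is finite. Thus $\tau_E(N)$ is infinite.

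It remains to note that $N=\Griff_1(E^3)$. Since $\operatorname{End}(E)$
has rank $4$, divisor classes span $H^2(E^3,\Q_\ell(1))$. By Poincar\'e
duality, the elements of $N$ vanish in $H^4(E^3,\Q_\ell(2))$, and so they
vanish in the torsion-free group $H^4(E^3,\Z_\ell(2))$.
\end{proof}

\begin{remark}\label{rem-conflict}
It is asserted in \cite{Gre} that homological and algebraic equivalence
agree in codimension two on supersingular abelian varieties over
$\overline{\F}_p$. Proposition~\ref{prop-infinite} is incompatible with
that assertion. We do not analyze the argument of \cite{Gre} here, and we
have kept our own proof at the level of residues so that it can be checked
directly.

The smallest test case is $p=q=2$, where one may take $E=C$ and
$\omega=du=\iota^*du=\omega'$. Lemma~\ref{lem-residue} says that $\tau_E$
has the value $1$ on the small diagonal of $E^3$. It vanishes on each
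curve that is contracted by one of the three projections. So it has the
value $1$ on the modified diagonal cycle of Gross and Schoen \cite{GS},
which is homologically trivial.
\end{remark}

\section{Quotients by graded derivations}\label{sec-quotients}

This section describes the ambient spaces in which our Fano varieties will
be cut out. The results are a graded form of standard facts about
quotients by foliations (cf.\ \cite{Eke}; for part (4), compare
\cite[\S5]{WW}).

Let $A$ be a polynomial ring over $k$ whose variables have positive
degrees, with sum $\sigma$. Let $\delta$ be a $k$-derivation of $A$ that
raises degrees by one and satisfies $\delta^p=0$. The graded subring
$B:=\ker\delta$ contains $A^p$. Hence $B$ is finitely generated, and
\[
\pi\colon Y:=\Proj A\longrightarrow P:=\Proj B
\]
is a finite homeomorphism. We use $\pi$ to identify the points of $Y$ with
those of $P$.

\begin{definition}\label{def-good}
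A point is \emph{good} if some homogeneous $b\in B$ of positive degree is
nonzero at the point and has the following two properties:
\begin{enumerate}
\item $B[1/b]$ contains a unit $t$ of degree $1$;
\item $A[1/b]$ contains an element $w$ of degree $-1$ with $\delta w=1$.
\end{enumerate}
The good points form open subsets $Y^\circ\subseteq Y$ and
$P^\circ\subseteq P$.
\end{definition}

\begin{proposition}\label{prop-quotient}
With the notation above:
\begin{enumerate}
\item $Y^\circ$ and $P^\circ$ are smooth, and $\pi$ is flat of degree $p$
over $P^\circ$. The sheaf $\OO_{P^\circ}(1)$ is invertible and pulls back
to $\OO_{Y^\circ}(1)$.
\item For every $j$, the operator $\delta^{p-1}$ induces a surjection of
$\OO_{P^\circ}$-modules
$\pi_*\OO_{Y^\circ}(j)\to\OO_{P^\circ}(j+p-1)$.
\item $\pi^*\OO(K_{P^\circ})\cong\OO_{Y^\circ}(p-1-\sigma)$.
\item There is a homomorphism
$\beta\colon\OO_{P^\circ}(p)\to\Omega_{P^\circ}$ such that, for each
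$z\in B_1$, the form $\beta(z^p)$ is locally exact with local primitives
$(zw)^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $b,t,w$ as in Definition~\ref{def-good}. Since $\delta^p=0$ and
$\delta w=1$, the ring $A[1/b]$ is free over the kernel $B[1/b]$ of
$\delta$, with basis $1,w,\dots,w^{p-1}$ \cite[Thm.~27.3]{Mat}. In degree
zero, $A[1/b]_0$ is free over $B[1/b]_0$ with basis
$1,tw,\dots,(tw)^{p-1}$. The ring $A[1/b]=A[1/b]_0[t^{\pm1}]$ is regular.
So $A[1/b]_0$ is regular, and by faithful flatness so is $B[1/b]_0$. The
element $t$ generates $\OO(1)$ on both charts. This proves (1).

The map $\delta^{p-1}\colon A[1/b]\to B[1/b]$ is $B[1/b]$-linear of degree
$p-1$. For $0\leq i,j\leq p-1$ it sends $w^{i+j}$ to $-1$ if $i+j=p-1$,
and to $0$ otherwise. This proves (2). It also shows that $\delta^{p-1}$
freely generates $\operatorname{Hom}_{B[1/b]}(A[1/b],B[1/b])$ as an
$A[1/b]$-module. Hence the relative dualizing sheaf of $\pi$ is
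$\OO_{Y^\circ}(1-p)$. The affine cone over $Y^\circ$ is a
$\mathbb G_m$-torsor over $Y^\circ$, and it is open in $\Spec A$.
Contracting the volume form of $\Spec A$ with the Euler vector field
therefore gives $\OO(K_{Y^\circ})\cong\OO_{Y^\circ}(-\sigma)$, and (3)
follows.

For (4), observe that $h:=(tw)^p$ lies in $B[1/b]_0$, and define
$\beta(t^p):=dh$. Another choice of $w$ differs from the given one by a
local section $g$ of $\OO_{P^\circ}(-1)$. This changes $h$ by $(tg)^p$ and
leaves $dh$ unchanged. Replacing $t$ by $ut$, for a unit $u$ of
$\OO_{P^\circ}$, multiplies both $t^p$ and $dh$ by $u^p$. So the local
definitions glue. Finally,
$\beta(z^p)=(z/t)^p\,dh=d\bigl((zw)^p\bigr)$.
\end{proof}

\section{The construction of Fano varieties through a given curve}
\label{sec-construction}

We now prove the extension result announced in the introduction.

\begin{proposition}\label{prop-extension}
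Let $\alpha$ be a nonzero, locally exact one-form on a smooth projective
curve $D$, vanishing to order at least $p$ at a point $o$. There is an
integer $d_0$ such that, for every sufficiently large $d$, there exist:
\begin{enumerate}
\item a smooth Fano variety $W$ of dimension $d$ and an ample line bundle
$H$ on $W$, with $-K_W\equiv(d-d_0)H$;
\item a homomorphism $\beta\colon H^{\otimes p}\to\Omega_W$ and a section
$z\in H^0(W,H)$ such that $\eta:=\beta(z^p)$ is locally exact;
\item a morphism $i\colon D\to W$ with $i^*\eta=\alpha$.
\end{enumerate}
\end{proposition}

We encode the pair $(D,\alpha)$ in a derivation of five weighted variables
and then adjoin $n$ further variables of degree one. The points that are
not good lie in a set of dimension at most five, whatever $n$ is. We avoid
them by cutting with six hypersurfaces through the image of $D$. The degree
of these hypersurfaces is independent of $n$, so their intersection is Fano
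when $n$ is large.

\subsection{Set-up}
Put $K:=k(D)$. The curve $D\setminus\{o\}$ is affine, so the exact sequence
\begin{equation}\label{eq-exact-forms}
0\longrightarrow\OO\xrightarrow{\ f\mapsto f^p\ }\OO
\xrightarrow{\ d\ }d\OO\longrightarrow0
\end{equation}
shows that $\alpha$ has a primitive $y$ that is regular away from $o$. As
$\alpha\neq0$, the function $y$ is not a $p$th power. Let $K':=K(\theta)$,
where $\theta^p=y$. Give a new variable $z$ the degree $1$, and equip
$K'[z^{\pm1}]$ with the derivation
\[
\delta:=z\,\frac{\partial}{\partial\theta}.
\]
Its kernel is $K[z^{\pm1}]$.

We call a homogeneous element $Fz^j$, with $F\in K'$, \emph{regular} at a
point $Q\in D$ if $F^p$ is a section of $\OO_D(pj\cdot o)$ near $Q$. The
elements that are regular everywhere span a graded subring $R$, and
\[
S:=R\cap\ker\delta=\bigoplus_{j\geq0}H^0(D,\OO_D(j\cdot o))\,z^j
\]
is the section ring of $\OO_D(o)$. As a section, $z\in S_1$ vanishes only
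at $o$.

Let $y_o$ be a primitive of $\alpha$ that is regular at $o$ and vanishes
there. The hypothesis on $\alpha$ implies that $y_o$ vanishes to order at
least $p$. Write $y-y_o=g^p$ with $g\in K$, and set
\[
w_1:=(\theta-g)/z,\qquad w_2:=\theta/z .
\]
Then $\delta w_1=\delta w_2=1$. Since $(\theta-g)^p=y_o$, the element $w_1$
is regular at $o$. The element $w_2$ is regular away from $o$.

By the Riemann--Roch theorem, for a large integer $m\geq2$ there are
sections $s\in S_m$ and $r\in S_{m+1}$, both nonzero at $o$, such that
\[
sw_1\in R\qquad\text{and}\qquad z^mw_2\in R .
\]
Indeed, the first condition only asks $s$ to vanish to prescribed orders at
finitely many points other than $o$. Fix these choices.

For $n\geq8$, consider the polynomial ring
\[
A:=k[z,s,r,a_1,a_2,x_1,\dots,x_n],
\]
where $z$ and the $x_l$ have degree $1$, $s$ has degree $m$, $r$ has degree
$m+1$, and $a_1,a_2$ have degree $m-1$. The sum of the degrees is
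$\sigma=n+4m$. Write $s_1:=s$ and $s_2:=z^m$, and let
\[
\delta:=s_1\frac{\partial}{\partial a_1}+s_2\frac{\partial}{\partial a_2}
+\sum_{l=1}^n x_l^2\frac{\partial}{\partial x_l}.
\]
This derivation raises degrees by one. We have $\delta^2a_j=0$ and
$\delta^px_l=p!\,x_l^{p+1}=0$, so the derivation $\delta^p$ is zero. We are
thus in the setting of \S\ref{sec-quotients}, and we keep its notation.
Here $\dim P=n+4$.

Define a graded homomorphism $\psi\colon A\to R$ by sending $z,s,r$ to the
sections with the same names, $a_j$ to $s_jw_j$, and every $x_l$ to $0$. It
commutes with $\delta$, so $\psi(B)\subseteq S$. The sections $z$ and $s$
have no common zero, and therefore $\psi$ induces a morphism
$i\colon D\to P$. Put
\[
\Delta:=i(D),\qquad
\Sigma:=\{x_lx_{l'}(x_l-x_{l'})=0\text{ for all }l,l'\}\subseteq P .
\]
At a point of $\Sigma$, all the nonzero coordinates $x_l$ are equal. So the
cone over $\Sigma$ in $\Spec A$ is the product of $\mathbb A^5$ with a
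finite union of lines, and $\dim\Sigma=5$.

\begin{lemma}\label{lem-good}
The points of $P\setminus\Sigma$ and the points of $\Delta$ are good.
Moreover, $i^*\beta(z^p)=\alpha$.
\end{lemma}

\begin{proof}
The following elements satisfy Definition~\ref{def-good}:
\[
\begin{array}{llll}
\text{where }x_lx_{l'}(x_l-x_{l'})\neq0:
& b=(x_lx_{l'}(x_l-x_{l'}))^p,
& t=\dfrac{x_lx_{l'}}{x_l-x_{l'}}, & w=-1/x_l;\\[2ex]
\text{at }i(o): & b=rs, & t=r/s, & w=a_1/s;\\[1ex]
\text{on }i(D\setminus\{o\}): & b=z, & t=z, & w=a_2/z^m.
\end{array}
\]
In the first line, $\delta$ kills $t^{-1}=1/x_{l'}-1/x_l$ because
$\delta(1/x_l)=-1$ for every $l$. On the last chart, $\beta(z^p)$ has the
primitive $(a_2/z^{m-1})^p$, which pulls back to $\theta^p=y$.
\end{proof}

\subsection{A linear system of bounded degree}
Let $g_1,\dots,g_N$ be homogeneous generators of the kernel of $\psi$ on
$k[z,s,r,a_1,a_2]$. Together with the $x_l$ they generate $\ker\psi$. This
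homogeneous prime ideal lies over the generic point of $\Delta$, so its
zero set is $\Delta$. Fix an integer $e$ that is divisible by $p$ and by
each $p\deg g_j$, and that satisfies
\begin{equation}\label{eq-e}
e\geq(2p-1)(m+2),\qquad e\geq m^2+mp .
\end{equation}
These conditions do not involve $n$. Let
\[
I:=B_e\cap\ker\psi .
\]

\begin{lemma}\label{lem-system}
Let $Q$ be a point of $P$, with maximal ideal $\mm\subset\OO_{P,Q}$.
\begin{enumerate}
\item If $Q\notin\Delta$, then some element of $I$ is nonzero at $Q$.
\item If $Q\notin\Sigma$, then $I\to\OO_P(e)\otimes\OO_{P,Q}/\mm^2$ is
surjective.
\item If $Q\in\Delta$, then the image of $I\to\OO_P(e)\otimes\mm/\mm^2$ has
dimension at least $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $x_l^e$ and $g_j^{e/\deg g_j}$ are $p$th powers in
$\ker\psi$, so they lie in $I$. Their common zero set is $\Delta$.

(2) The point $Q$ is good, and we may assume that $x_1$ is nonzero at $Q$.
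Put $e':=e-2p+1$. For every $F\in A_{e'}$, the element
$x_1^p\,\delta^{p-1}(F)$ lies in $I$. By
Proposition~\ref{prop-quotient}(2), it is enough to show that $A_{e'}$
surjects onto $\OO_Y(e')\otimes\OO_{Y,Q}/\mm^2\OO_{Y,Q}$.

Let $\mathfrak n$ be the maximal ideal of $\OO_{Y,Q}$. The local ring
$\OO_{Y,Q}/\mm\OO_{Y,Q}$ has length $p$. Hence
$\mathfrak n^p\subseteq\mm\OO_{Y,Q}$, and
$\mathfrak n^{2p}\subseteq\mm^2\OO_{Y,Q}$. The chart $\{x_1\neq0\}$ of $Y$
is an affine space with coordinates $v/x_1^{\deg v}$, where $v$ runs over
the other variables. Every variable has degree at most $m+1$, and
$e'\geq(2p-1)(m+1)$ by \eqref{eq-e}. So $x_1^{-e'}A_{e'}$ contains all
polynomials of degree at most $2p-1$ in these coordinates. Those
polynomials surject onto $\OO_{Y,Q}/\mathfrak n^{2p}$.

(3) Choose $j\in\{1,2\}$ with $s_j$ nonzero at $Q$, and set
\[
G_l:=x_l\,(s_j+a_jx_l)^{p-1},\qquad 1\leq l\leq n .
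\]
From $\delta(s_j+a_jx_l)=x_l(s_j+a_jx_l)$ we get
$\delta G_l=p\,x_lG_l=0$. So $G_l$ is an element of $B\cap\ker\psi$ of
degree $1+m(p-1)$.

By \eqref{eq-e}, the integer $e-1-m(p-1)$ is at least $m^2$, so it is a
nonnegative integral combination of $m$ and $m+1$. At $Q$, either $z$ is
nonzero or both $r$ and $s$ are nonzero. In either case there is a monomial
$M$ in $z,r,s$ of degree $e-1-m(p-1)$ that is nonzero at $Q$. Then
$MG_l\in I$.

At a point of $\Spec A$ above $Q$ all the $x_l$ vanish, and the
differential of $MG_l$ there is $Ms_j^{p-1}dx_l$. These $n$ differentials
are linearly independent. Hence so are the images of the $MG_l$ in
$\OO_P(e)\otimes\mm/\mm^2$.
\end{proof}

\subsection{The complete intersection}

\begin{proof}[Proof of Proposition~\ref{prop-extension}]
Let $(F_1,\dots,F_6)$ be a general point of $I^{\oplus6}$, and let
$W'\subseteq P$ be the closed subscheme that it defines. Then $W'$ contains
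$\Delta$. We make three dimension counts, using the three parts of
Lemma~\ref{lem-system} in turn.

For a point of $\Sigma\setminus\Delta$, the tuples that vanish there have
codimension $6$ in $I^{\oplus6}$. As $\dim\Sigma=5$, the scheme $W'$ does
not meet $\Sigma\setminus\Delta$. By Lemma~\ref{lem-good},
$W'\subseteq P^\circ$.

For a point of $P\setminus\Sigma$, consider the tuples that vanish there
and have linearly dependent differentials. They have codimension
$6+(\dim P-5)=\dim P+1$. So $W'$ is smooth of codimension $6$ away from
$\Sigma$.

For a point of $\Delta$, the tuples with linearly dependent differentials
have codimension at least $n-5>1\geq\dim\Delta$. So $W'$ is smooth of
codimension $6$ along $\Delta$ as well.

Let $W$ be the connected component of $W'$ that contains $\Delta$. It is a
smooth projective variety of dimension $d=n-2$, and $H:=\OO_P(1)|_W$ is an
ample line bundle. By adjunction and Proposition~\ref{prop-quotient}(3),
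the line bundles $\OO(-K_W)$ and $H^{\otimes(n+4m+1-p-6e)}$ have isomorphic
pull-backs to the finite cover $\pi^{-1}(W)$. Therefore
\[
-K_W\equiv(d-d_0)H,\qquad d_0:=6e+p-4m-3 .
\]
The integer $d_0$ is independent of $n$, and $W$ is Fano as soon as
$d>d_0$.

Restricting $\beta$ to $W$ and composing with $\Omega_{P^\circ}|_W\to
\Omega_W$ gives (2). Since $D$ is reduced, $i$ factors through $W$, and (3)
follows from Lemma~\ref{lem-good}.
\end{proof}

\section{One-cycles on the resulting Fano varieties}\label{sec-main}

\subsection{Set-up}
Let $(E,\omega)$ be the base change to $k$ of the pair from
\S\ref{sec-hermitian}. Choose a rational function $f$ on $E$ that has a
simple zero, and let $\rho\colon D\to E$ be the normalization of $E$ in
$k(E)(f^{1/(p+1)})$. This cover has degree $p+1$, and it is totally and
tamely ramified over the simple zero. So $\alpha:=\rho^*\omega$ is a
nonzero, locally exact form with a zero of order $p$.

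Apply Proposition~\ref{prop-extension} to $(D,\alpha)$ three times, in any
three sufficiently large dimensions. We obtain data
$(W_j,H_j,\beta_j,\eta_j,i_j)$ for $j=1,2,3$. Put
\[
X:=W_1\times W_2\times W_3 .
\]
This is a smooth Fano variety, and its dimension can be any sufficiently
large integer. Let $\tau\colon A_1(X)\to k$ be the homomorphism attached to
the pull-backs of $\eta_1,\eta_2,\eta_3$.

\subsection{The values of the triple product}

\begin{lemma}\label{lem-bounded}
For every $g\geq0$, the group $\tau(A_1(X)_{\leq g})$ is finite. It is zero
if $2g-2<p$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset X$ be a curve of geometric genus at most $g$ with
$\tau(\Gamma)\neq0$. Let $\nu_j\colon\widetilde\Gamma\to W_j$ be the three
projections of its normalization. The bracket is trilinear, so each
$\nu_j^*\eta_j$ is nonzero. Thus $\nu_j$ is nonconstant, and $\beta_j$
induces a nonzero map $\nu_j^*H_j^{\otimes p}\to\Omega_{\widetilde\Gamma}$.
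Comparing degrees gives
\[
p\leq p\deg\nu_j^*H_j\leq 2g-2 .
\]
This proves the second assertion.

It also bounds the degree of $\Gamma$ with respect to the ample line bundle
$H_1\boxtimes H_2\boxtimes H_3$. Effective one-cycles of bounded degree are
parameterized by finitely many Chow varieties, so they fall into finitely
many algebraic equivalence classes. Hence $\tau(A_1(X)_{\leq g})$ is a
finitely generated subgroup of $k$, and such a subgroup is finite.
\end{proof}

\begin{lemma}\label{lem-transfer}
There is a $p$-primary torsion subgroup $G\subseteq\Griff_1(X)$ such that
$\tau(G)$ is infinite.
\end{lemma}

\begin{proof}
Consider the correspondence
\[
E^3\xleftarrow{\ \boldsymbol\rho\ }D^3\xrightarrow{\ \boldsymbol i\ }X,
\qquad
\boldsymbol\rho:=\rho\times\rho\times\rho,\quad
\boldsymbol i:=i_1\times i_2\times i_3 .
\]
The map $\boldsymbol\rho$ is finite and flat of degree $(p+1)^3$. The
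homomorphism
$\boldsymbol i_*\boldsymbol\rho^*\colon A_1(E^3)\to A_1(X)$ preserves
homological triviality. Since $i_j^*\eta_j=\rho^*\omega$, the triples of
forms on $X$ and on $E^3$ have the same pull-back to $D^3$. Applying
Proposition~\ref{prop-tau}(2) to both maps, we find for every
$Z\in A_1(E^3)$ that
\[
\tau(\boldsymbol i_*\boldsymbol\rho^*Z)
=\tau_E(\boldsymbol\rho_*\boldsymbol\rho^*Z)
=(p+1)^3\,\tau_E(Z)=\tau_E(Z).
\]

Let $G$ be the image of $\Griff_1(E^3_{\overline{\F}_p})$ under base change
to $k$ followed by $\boldsymbol i_*\boldsymbol\rho^*$. The bracket commutes
with base change, so $\tau(G)$ is infinite by
Proposition~\ref{prop-infinite}. Gordon and Joshi \cite[Thm.~5.1]{GJ} prove
that the Griffiths group in codimension two of a supersingular abelian
variety over $\overline{\F}_p$ is $p$-primary torsion. Hence $G$ is
$p$-primary torsion.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
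By Lemma~\ref{lem-transfer}, the image of $\tau$ is infinite. By
Lemma~\ref{lem-bounded}, the image of $A_1(X)_{\leq g}$ is finite. This
proves (1).

The restriction of $\tau$ to $\Griff_1(X)$ has infinite image and factors
through $\Griff_1(X)/p$, so this quotient is infinite. For the same reason
$G/p$ is infinite. Suppose that $G[p]$ were finite. Then the $p$-primary
group $G$ would embed in $(\Q_p/\Z_p)^N$ for some $N$. It would be the sum
of a divisible group and a finite group, and $G/p$ would be finite. Hence
$G[p]$ is infinite, which proves (2).
\end{proof}

\section{Future research directions}

\begin{question}
Can a smooth Fano variety of Picard number one have an infinite Griffiths
group of one-cycles?
\end{question}

In our examples the three one-forms arise from three different line
bundles, one on each factor. To reach Picard number one by this method, one
would need all three to arise from a single ample line bundle.

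\begin{question}
For a given $p$, what is the least dimension of a smooth Fano variety whose
one-cycles are not generated by rational curves?
\end{question}

We have made no attempt to minimize the integers $m$ and $e$ of
\S\ref{sec-construction}. In characteristic $2$, the fourfold of Waldron
and Witaszek \cite{WW} is a natural first case to examine.

\end{document}
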